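# Partial Regularity for Minimizers in Nonlinear Elasticity with Physical Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider strictly quasiconvex elastic energies in dimensions two and three whose density tends to infinity as the Jacobian tends to zero. Minimizers are shown to have a Hölder continuous gradient and a positive Jacobian on an open set of full measure. For the same growth class, quasiconvexity in the sense of Ball and Murat is shown to be equivalent to weak lower semicontinuity.

## 1 Introduction

This paper concerns minimizers of the elastic energy

$$\mathcal F(u):=\int_\Omega W(x,u,Du)\,dx,\tag{1.1}$$

where $\Omega\subset\mathbb R^n$ is open and bounded, $n\in\{2,3\}$, and $u:\Omega\to\mathbb R^n$ satisfies $\det Du>0$ almost everywhere. The energies of interest obey the physical condition

$$W(x,y,F)\to+\infty\quad\text{as }\det F\to0^+.\tag{1.2}$$

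Partial regularity under (1.2) is a long-standing open problem. Theorem 1.1 proves it for a class that includes compressible neo-Hookean energies in the plane and Ogden-type energies with sufficiently large exponents in space. Nothing is assumed about the minimizer beyond finite energy.

### 1.1 Literature Review

Ball proved that polyconvex energies satisfying (1.2) have minimizers [3], and gave growth conditions under which these are homeomorphisms [4]. His problem list [5, Section 2] asks whether minimizers are smooth, whether they solve the Euler–Lagrange system, and whether their Jacobian stays away from zero. Its Problem 1 asks for an existence theorem under quasiconvexity.

The partial regularity theorems of Evans [15] and Acerbi and Fusco [1], and the polyconvex results of Fusco and Hutchinson [20], concern finite-valued integrands. So does the theorem of Goodrich, Scilla and Stroffolini [21] for Orlicz growth and discontinuous coefficients. In the finite-valued theory, De Filippis, Kristensen, Mingione and Strong [12] have recently bounded the dimension of the singular set. Guerra and Tione [22] have shown that strong polyconvexity does not exclude singularities.

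To our knowledge, the published regularity results of this kind under a determinant constraint are conditional. Bauman, Owen and Phillips [7] start from planar solutions of class $C^{1,\beta}$. Evans and Gariepy [16] treat area-preserving minimizers that are Lipschitz. Foss [19] and Bevan [8] impose additional conditions on a planar minimizer.

On the existence side, Koumatos, Rindler and Wiedemann [23] work with exponents below the dimension. Conti and Dolzmann [10] identify the relaxed energy when the quasiconvex envelope is polyconvex.

### 1.2 Strategy of the proof

The argument of [21] handles a growth function without homogeneity by means of two quantities. One is an excess built from a shift of the growth function. The other is a Morrey-type product of the scale and the size of the gradient, which stays bounded while the gradient blows up from scale to scale. Our excess resembles the first, with a multiplicative shift. A quantity loosely resembling the second appears in the construction of comparison maps.

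That construction is the main difficulty, and it requires topological tools that are not in [21]. A Caccioppoli inequality needs a map joining $u$ to an affine map, and the usual convex combination destroys the sign of the Jacobian. Proposition 3.3 joins them using compositions only.

We divide a thin shell into Whitney cubes and transplant $u$, through an immersion, to a neighbourhood of their faces. This step is modelled on the work of Edwards and Kirby [13] and Sullivan [25], and uses a finiteness device in the spirit of Tukia and Väisälä [26]. It leaves a hole in every cube.

We close each hole by shrinking it to a point in both the domain and the target, as in Brown's proof of the Schoenflies theorem [9]. At stage $k$ the distortion $N_k$ is very large, but the scale $\varrho_k$ is so small that the Morrey-type quantity

$$\Theta_k:=\varrho_k^{\,n}N_k^{\,m+n}$$

stays bounded. Here $m$ is a growth exponent of the energy. This requires $\log N_k$ to grow only polynomially in $k$. We obtain that bound from the Riemann mapping theorem for $n=2$, and from a quantitative form of Alexander's theorem [2] for $n=3$.

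### 1.3 Assumptions and statement of the main results

Let $\mathbb M_+$ be the set of $n\times n$ matrices with positive determinant. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $[A]:=\max\{\|A\|,\|A^{-1}\|\}$. Cubes are denoted by $Q_r(x_0):=x_0+(-r,r)^n$.

The growth is described by a continuous function $\varphi:\mathbb M_+\to[1,\infty)$ with the following properties.

- **(φ1)** $\varphi(F)\to\infty$ as $\det F\to0$.
- **(φ2)** $\varphi(AFB)\le L\varphi(F)$ for all $A,B,F\in\mathbb M_+$ with $[A],[B]\le2$.
- **(φ3)** If $n=2$, then $|F|^2\le L\varphi(F)$. If $n=3$, then $|F|^p+|F^{-1}|^p\det F\le L\varphi(F)$ for some $p>3$.

A map $v\in W^{1,n}(U;\mathbb R^n)$ has *finite energy* if $\det Dv>0$ a.e. and $\varphi(Dv)\in L^1(U)$. The shifted growth function and the excess are

$$V(F):=\min\{1,|F-I|^2\}\,\varphi(F),\qquad \Phi(x_0,r,A):=\frac1{|Q_r|}\int_{Q_r(x_0)}V(A^{-1}Du)\,dx .$$

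On $W:\Omega\times\mathbb R^n\times\mathbb M_+\to\mathbb R$ we impose four conditions.

- **(W1)** *Smoothness:* $W$, $D_FW$ and $D_F^2W$ are continuous.
- **(W2)** *Growth:* $|W(x,y,F)|+|D_FW(x,y,F)F^T|\le L\varphi(F)$.
- **(W3)** *Strict quasiconvexity:* for every compact $\mathcal K\subset\mathbb M_+$ there is $\nu>0$ such that
$$\int_{Q_1}\big(W(x,y,Dw(z))-W(x,y,A)\big)\,dz\ge\nu\int_{Q_1}V(A^{-1}Dw)\,dz$$
for all $x,y$, all $A\in\mathcal K$, and all $w$ of finite energy with $w(z)-Az$ compactly supported in $Q_1$.
- **(W4)** *Hölder dependence:* for some $\sigma\in(0,1]$,
$$|W(x,y,F)-W(x',y',F)|\le L(|x-x'|+|y-y'|)^\sigma\varphi(F).$$

A *minimizer* is a map $u$ of finite energy such that $\mathcal F(u)\le\mathcal F(w)$ whenever $w$ has finite energy and $w-u$ is compactly supported in a cube contained in $\Omega$.

**Theorem 1.1.** *Assume (φ1)–(φ3) and (W1)–(W4), and let $u$ be a minimizer of (1.1). Then*

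$$\Omega_0:=\Big\{x_0\in\Omega:\ \liminf_{r\searrow0}\Phi(x_0,r,A)=0\ \text{ for some }A\in\mathbb M_+\Big\}$$

*is open and $|\Omega\setminus\Omega_0|=0$. In $\Omega_0$ the gradient $Du$ is locally Hölder continuous and $\det Du>0$. If $W$ is smooth, then $u$ is a smooth solution of the Euler–Lagrange system in $\Omega_0$.*

**Theorem 1.2.** *Let $W=W(F)\ge0$ be continuous on $\mathbb M_+$ and equal to $+\infty$ elsewhere. Suppose that $\varphi=1+W$ satisfies (φ1)–(φ3). Then $\mathcal F$ is sequentially weakly lower semicontinuous on $W^{1,n}(\Omega;\mathbb R^n)$ if and only if*

$$\int_{Q_1}W(A+D\zeta)\,dx\ge|Q_1|\,W(A)\tag{1.3}$$

*for all $A\in\mathbb M_+$ and all compactly supported $\zeta\in W^{1,n}(Q_1;\mathbb R^n)$. In that case $\mathcal F$ attains its minimum in every Dirichlet class that contains a map of finite energy.*

**Remark 1.3.** Both theorems apply, with $\varphi=1+W$, to

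$$n=3:\quad W=|F|^a+|\operatorname{cof}F|^b+(\det F)^2+(\det F)^{-s},\qquad a,b>3,\quad s>\frac{2b}{b-3},$$

which is the range of exponents used in [4]. They also apply to

$$n=2:\quad W=|F|^2-2\log\det F\quad\text{or}\quad W=|F|^2+(\det F)^{-s},\quad s>0.$$

Young's inequality gives (φ3). For (W3), each term is a convex function of minors, and we subtract its tangent at $A$. This changes $W$ by a null Lagrangian. The remainder $\mathcal B$ satisfies $\mathcal B\ge c|F-A|^2$ and $W\le C(1+\mathcal B)$, and therefore $\mathcal B\ge\nu V(A^{-1}F)$.

Three-dimensional energies of quadratic growth are not covered. We make no assertion about $u$ on the singular set, and we do not decide whether it suffices to test (1.3) with Lipschitz maps.

## 2 Preliminaries and basic results

### 2.1 Basic facts on the growth function

By polar decomposition, a matrix $A\in\mathbb M_+$ with $[A]\le N$ is a product of at most $1+\log_2N$ matrices in $\mathbb M_+$ with $[\,\cdot\,]\le2$. Hence (φ2) gives an exponent $m$ such that, for $[A],[B]\le N$,

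$$\varphi(AFB)\le cN^m\varphi(F),\tag{2.1}$$

$$V(AFB)\le cN^m\big(V(F)+|AB-I|^2\big).\tag{2.2}$$

The second inequality is our change-of-shift formula. It follows from the first after increasing $m$, because $\varphi(F)\le4V(F)$ when $|F-I|\ge\frac12$ and $\varphi(F)\le c$ otherwise. We also have $\varphi\le c(1+V)$ and $|F-I|^2\le cV(F)$. If $n=3$, then $|F-I|^p\le cV(F)$.

### 2.2 Lemmas on maps of finite energy

Maps of finite energy are continuous, by Morrey's embedding if $n=3$ and by the Vodop'yanov–Gol'dstein theorem if $n=2$. They satisfy

$$\int_U\psi(v)\det Dv\,dx=\int\psi(y)\deg(v,U,y)\,dy\tag{2.3}$$

for relatively compact open $U$ and $\psi\in C_c(\mathbb R^n\setminus v(\partial U))$; see [17]. We set

$$O:=\{\tfrac12<|x|<3\},\qquad O':=\{0.6<|x|<2.8\},\qquad \mathcal E(v;U):=\int_U\big(V(Dv)+|v-x|^2\big)\,dx .$$

**Lemma 2.1.**

1. *Families of maps with $\int\varphi(Dv)\le\Lambda$ are locally equicontinuous. There is $\gamma>0$ such that, if $E:=\int_{Q_4}V(Dv)\le1$ and $v-x$ has mean zero on $Q_4$, then $|v-x|\le cE^\gamma$ on $Q_2$.*
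2. *Let $v$ have finite energy on $O$, with $|v-x|\le10^{-2}$. Then the preimage of every connected open set $D\subset O'$ is connected.*
3. *If in addition $n=3$, then every $y\in O'$ has exactly one preimage, and $\int_{O'}|D(v^{-1})|^p\le L\int_O\varphi(Dv)$.*

*Proof.* (1) For $n=3$ use Morrey's inequality. For $n=2$, (2.3) implies that $v$ maps each disc into the convex hull of the image of its boundary. Equicontinuity then follows from the Courant–Lebesgue lemma. Around $x\in Q_2$ there is a circle of radius between $\rho:=E^{1/4}/2$ and $2\rho$ on which $|v-\mathrm{id}|\le cE^{1/2}/\rho$. The convex hull property gives $|v(x)-x|\le cE^{1/4}$.

(2) The degree of $v$ equals one on $O'$. By (2.3), each component of $v^{-1}(D)$ contributes a positive integer to it.

(3) By (2.3) and the area formula, a.e. $y\in O'$ has a single preimage $g(y)$. Following [4], test Piola's identity

$$\operatorname{div}\big(\operatorname{adj}Dv\,\psi(v)\big)=(\operatorname{div}\psi)(v)\det Dv,\qquad\psi\in C_c^\infty(O';\mathbb R^3),$$

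with the coordinate functions. This shows that $Dg=(Dv)^{-1}\circ g$ weakly, and (φ3) gives the bound. Thus $g$ has a continuous representative. The identity $g\circ v=\mathrm{id}$ holds a.e. in $v^{-1}(O')$, hence everywhere there. ∎

**Lemma 2.2.** *Let $\alpha$ be smooth with $\det D\alpha>0$ near a compact set $K$. Let $v$ have finite energy on an open set $U\supset\alpha(K)$, with $|v-x|\le\delta$. If $\delta$ is small, there is a unique $w$ on $K$ with $\alpha\circ w=v\circ\alpha$ and $|w-x|\le c\delta$. It satisfies*

$$\mathcal E(w;\operatorname{int}K)\le c\,\mathcal E(v;U).$$

*The constants depend only on $\alpha$, $K$ and $\varphi$.*

*Proof.* The local inverses of $\alpha$ define $w$ and give $|w-x|\le c|v\circ\alpha-\alpha|$. We have $Dw=D\alpha(w)^{-1}Dv(\alpha)D\alpha$ and $|D\alpha(w)^{-1}D\alpha-I|\le c|w-x|$. Apply (2.2) and change variables, noting that $\alpha$ has bounded multiplicity on $K$. ∎

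We call $w$ the *lift* of $v$ by $\alpha$.

### 2.3 Results from geometric topology

We use three published theorems.

**(T1)** *The relative h-principle for immersions* [14, §7.2]. Let $X\subset Y\subset\mathbb R^n$ be compact polyhedra of dimension at most $n-1$. Let $\alpha$ be smooth near $X$, and let $G:Y\to\mathbb M_+$ be continuous with $G=D\alpha$ on $X$. Then there is a smooth map $\tilde\alpha$ near $Y$, equal to $\alpha$ near $X$, such that $D\tilde\alpha|_Y$ is homotopic to $G$ in $\mathbb M_+$ relative to $X$.

**(T2)** *The geometric sphere theorem* [24, Theorem 7]. Let $M$ be a compact Riemannian 3-manifold with strictly convex boundary. Then $\pi_2(M)$ is generated as a $\pi_1(M)$-module by maps $f_1,\dots,f_l:\mathbb S^2\to M$ with two properties. Each $f_i$ has least area among maps outside the submodule generated by its predecessors. Each $f_i$ is a smooth embedding or double covers an embedded projective plane.

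**(T3)** *The planar extension theorem* [11]. A $K$-bi-Lipschitz embedding of the unit circle in the plane extends to a $CK^4$-bi-Lipschitz embedding of the disc.

Applying (T3) also to the exterior, after an inversion, gives an extension to the whole plane with constant $CK^C$.

A *marked immersion* along $X$ is a germ $\alpha$ along $X$ together with a homotopy in $\mathbb M_+$ from $(D\alpha/\|D\alpha\|)|_X$ to the constant $I$. By (T1) and the homotopy extension property, every marked immersion along $X$ extends to one along $Y$.

### 2.4 A quantitative form of Alexander's theorem

Give $\mathbb S^3=\mathbb R^3\cup\{\infty\}$ the chordal metric. An embedded sphere is *$K$-standard* if a $K$-bi-Lipschitz homeomorphism of $\mathbb S^3$ maps it onto the equator. A surface is *$N$-cubical*, where $N\ge2$, if it lies in $B_3$ and is a union of faces of a cubical grid of mesh $1/N$. In this subsection $C$ denotes absolute constants.

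**Lemma 2.3.** *Let $D_1,D_2,D_3$ be $N$-cubical discs on the same grid, with common boundary $\ell$ and otherwise disjoint. If $D_1\cup D_2$ is $K$-standard, then a $(KN)^C$-bi-Lipschitz homeomorphism of $\mathbb S^3$ maps $D_1\cup D_3$ onto $D_2\cup D_3$.*

*Proof.* Map $D_1\cup D_2$ onto the equator. Straighten the image of $\ell$ by (T3), using stereographic projection from the image of the centre of a face, and suspend the resulting map of the equator. We obtain a $(KN)^C$-bi-Lipschitz homeomorphism $f$ of $\mathbb S^3\subset\mathbb C^2$ with

$$f(\ell)=\{z_1=0\},\qquad f(D_1)=\{z_1\ge0\},\qquad f(D_2)=\{z_1\le0\}.$$

Since the discs are cubical, $\operatorname{dist}(x,\ell)\le CN\operatorname{dist}(x,D_1\cup D_2)$ for $x\in D_3$. As $D_3\setminus\ell$ is connected, after a reflection its image lies in $\{\pi+\varepsilon\le\arg z_1\le2\pi-\varepsilon\}$, where $\varepsilon=(KN)^{-C}$.

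Choose a $C/\varepsilon$-bi-Lipschitz circle homeomorphism $g$ that fixes this arc and sends $0$ to $\pi$. Conjugate $(z_1,z_2)\mapsto(|z_1|e^{ig(\arg z_1)},z_2)$ by $f$. ∎

An $N$-cubical sphere is *terraced* if it bounds a set $\bigcup_jR_j\times[t_j,t_{j+1}]$, where the $R_j$ are planar surfaces with boundary, made of grid squares, and $\partial R_j\cap\partial R_{j+1}=\emptyset$.

**Lemma 2.4.** *A terraced $N$-cubical sphere is $\exp(N^C)$-standard.*

*Proof.* The sphere consists of *floors*, which are connected horizontal surfaces, and *walls* $\ell\times[t_j,t_{j+1}]$, where $\ell$ is a component of $\partial R_j$. Each wall joins two floors and separates the sphere. So the floors are the vertices of a tree whose edges are the walls.

Let $D_\ell$ be the planar disc bounded by $\ell$. Define the *size* $a_\ell$ of the wall as the number of grid squares in $D_\ell$ divided by $200N^3$. Then $a_\ell<1/(4N)$.

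Given a subtree $T$, call a wall *internal* if both of its ends belong to $T$, and *cut* if exactly one does. Call $T$ *admissible* if no cut wall is larger than an internal wall. Form $S(T)$ from the floors and internal walls of $T$. For each cut wall, add the part of height $a_\ell$ adjacent to $T$ and cap it with a horizontal copy of $D_\ell$.

If $T$ is admissible, $S(T)$ is an embedded $200N^3$-cubical sphere. Indeed, a wall nested inside a cut wall of the same layer is smaller. It is therefore absent, or is itself cut before it reaches the cap. Let $\kappa(T)$ be the logarithm of the best constant for which $S(T)$ is standard.

By (T3), the boundaries of all the prisms $D_\ell\times[t,t']$ used below are $N^C$-standard.

Suppose $T$ is a single floor. Lemma 2.3 replaces the capped wall over each hole of the floor by the flat disc filling that hole. After at most $CN^2$ such moves we reach the boundary of a prism. Hence $\kappa(T)\le CN^3$.

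Otherwise, remove a smallest internal wall. This gives admissible subtrees $T_1,T_2$, labelled so that $\#T_2\le\#T_1$. The prism $\Pi=D_\ell\times[t_j+a_\ell,t_{j+1}-a_\ell]$ meets $S(T)$ only along its lateral side. Apply Lemma 2.3 first with $D_1\cup D_2=S(T_2)$ and then with $D_1\cup D_2=\partial\Pi$. This carries $S(T)$ to $S(T_1)$, so

$$\kappa(T)\le\kappa(T_1)+C_0\kappa(T_2)+C_0\log N .$$

Fix $q$ with $2^q\ge C_0+2$. Since $(i+j)^q-i^q\ge(2^q-1)j^q$ for $i\ge j$, induction gives $\kappa(T)\le CN^3(\#T)^q$. The full tree is admissible and has at most $CN^3$ vertices. ∎

**Proposition 2.5.** *Let $0<\varepsilon\le1/10$. Let $f:\mathbb S^2\to B_2\setminus B_{1/2}$ be smooth and $\varepsilon^{-1}$-Lipschitz, with nonzero winding number about the origin. Then the $\varepsilon$-neighbourhood of $f(\mathbb S^2)$ contains an $\exp(\varepsilon^{-C})$-standard sphere enclosing the origin.*

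*Proof.* *Step 1: an embedded sphere of controlled area.* Choose a connected smooth compact domain $M$ that contains $f(\mathbb S^2)$ in its interior and lies in its $\varepsilon/4$-neighbourhood. Increase the Euclidean metric conformally near $\partial M$, away from $f(\mathbb S^2)$, so that $\partial M$ becomes strictly convex.

The winding number is a $\pi_1$-invariant homomorphism $\pi_2(M)\to\mathbb Z$. Take the first $f_i$ in (T2) on which it is nonzero. Its area is at most that of $f$, and no projective plane embeds in $\mathbb R^3$. We obtain a smooth embedded sphere $S_0\subset M$ that encloses the origin and has area at most $4\pi\varepsilon^{-2}$.

*Step 2: a cubical sphere.* By averaging over translations, choose a grid of mesh $\varepsilon/20$ that is transverse to $S_0$ and whose edges meet $S_0$ in at most $\varepsilon^{-C}$ points. Intersect $S_0$ with the faces and discard the closed curves interior to a face. The remaining graph $\Gamma$ meets the boundary of each cube in disjoint simple closed curves.

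We redraw $\Gamma$ on a subgrid of mesh at least $\varepsilon^C$, keeping its combinatorics. On each edge, move the vertices to the middle third, preserving their order. In each face, fix a corner. Replace each arc by a rectilinear inward offset of the boundary interval that it cuts off from this corner. Larger intervals receive larger depths, all less than a third of the side.

Next, in each cube fix a vertex. Each curve of $\Gamma$ on the boundary of the cube bounds a disc there that avoids this vertex. Push these discs perpendicularly into the cube, keeping their boundaries fixed. Larger discs go deeper, and all depths are less than the mesh of the subgrid.

The resulting discs are disjoint within each cube. Together they form a closed embedded surface $S_1$, which is $N$-cubical with $N\le\varepsilon^{-C}$.

A thin neighbourhood of $\Gamma$ in $S_1$ is homeomorphic to a thin neighbourhood of $\Gamma$ in $S_0$, so it is planar. Its complement in $S_1$ consists of discs. Thus all components of $S_1$ are spheres.

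Each edge of the original grid meets $S_0$ and $S_1$ equally often. Counting modulo two along an edge path from near the origin to infinity, we find a component $\partial X$ of $S_1$ whose bounded side $X$ contains the origin.

*Step 3: a terraced sphere.* At a horizontal grid plane, let $R^-$ and $R^+$ be the slices of $X$ just below and just above it. Since $\partial X$ is a manifold, the cubes of $X$ around any grid edge or vertex are connected through faces, and so are the cubes of the complement. It follows that $R^\pm$ and $J=R^-\cap R^+$ are planar surfaces with boundary.

Within distance $1/(4N)$ of this plane, replace $X$ by the prism over $J$ shrunk by $1/(4N)$ in the maximum norm. This cuts $\partial X$ along $\partial J$ and inserts annuli, so the boundary remains a sphere.

Doing this at every level gives a terraced $4N$-cubical sphere. It encloses the origin and lies within $\varepsilon$ of $f(\mathbb S^2)$. Lemma 2.4 completes the proof. ∎

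## 3 Partial regularity for elastic energies

### 3.1 Comparison maps with positive Jacobian

In the next two lemmas, $v$ has finite energy on $O$, with

$$\int_O\varphi(Dv)\,dx\le\Lambda,\qquad|v-x|\le\delta\le10^{-2}.$$

For $k\ge1$ put

$$r_k:=1+\frac1{4k},\qquad U_k:=B_{3/4}\cup\{x\in O:|v(x)|<r_k\}.$$

Then $\overline U_{k+1}\subset U_k\subset B_{3/2}$, and $U_k$ is connected by Lemma 2.1(2). Its complement is also connected. Indeed, it is the decreasing intersection, as $r\uparrow r_k$, of the closures of the connected sets $v^{-1}(\{r<|y|<5/2\})\cup(\mathbb R^n\setminus B_2)$.

**Lemma 3.1.** *There are $q\ge1$, $C=C(\Lambda)$ and locally bi-Lipschitz embeddings $P_k:B_2\to U_k$ such that*

$$U_{k+1}\subset P_k(B_1),\qquad[DP_k]\le\exp(Ck^q)\quad\text{a.e.}$$

*Proof.* *The case $n=2$.* The domain $U_k$ is simply connected. Let $f:B_1\to U_k$ be a Riemann map with $f(0)=0$, so that $\frac34\le|f'(0)|\le\frac32$.

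Let $b=\max\{|v|,1\}$, extended by $1$ on $B_{3/4}$. The function $b\circ f$ has Dirichlet integral at most $c\Lambda$ and tends to $r_k$ at $\partial B_1$. It is less than $r_{k+1}$ on the connected set $Y=f^{-1}(U_{k+1})$, which contains $0$.

If $z\in Y$ and $|z|>\frac12$, every circle about $z$ with radius in $(1-|z|,\frac12)$ meets both $Y$ and $\partial B_1$. Integration over these circles gives

$$(r_k-r_{k+1})^2\log\frac1{2(1-|z|)}\le c\Lambda .$$

Hence $Y\subset B_{1-2\eta}$ with $\eta=\exp(-Ck^4)$. By Koebe's distortion theorem, $|f'|^{\pm1}\le c\eta^{-3}$ on $B_{1-\eta}$. Compose $f$ with a radial map that takes $B_1$ to $B_{1-2\eta}$ and $B_2$ to $B_{1-\eta}$.

*The case $n=3$.* By Lemma 2.1(3) and Morrey's inequality, $v$ and $v^{-1}$ have Hölder norms bounded in terms of $\Lambda$. Mollify $v^{-1}$ at a scale polynomially small in $k$, and restrict it to the sphere of radius $(r_k+r_{k+1})/2$.

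For some $\varepsilon\ge(Ck)^{-q'}$, with $q'$ depending only on $p$, this gives an $\varepsilon^{-1}$-Lipschitz map with winding number one. The $2\varepsilon$-neighbourhood of its image lies in $U_k\setminus U_{k+1}$.

Proposition 2.5 provides a $K$-standard sphere, $K=\exp(\varepsilon^{-C})$, enclosing the origin. It has distance at least $\varepsilon$ from the connected sets $U_{k+1}$ and $\mathbb R^3\setminus U_k$, and therefore separates them.

The standardizing map sends $U_{k+1}$ into an open hemisphere, whose $c\varepsilon/K$-neighbourhood lies in the image of $U_k$. Parametrize the hemisphere by $B_1$ and this neighbourhood by $B_2$, and compose with the inverse of the standardizing map. ∎

**Lemma 3.2 (Filling a hole).** *Let $M\ge1$. If $\delta\le\delta_0(\Lambda,M)$, there is $\hat v$ of finite energy on $B_3$ such that $\hat v=v$ for $|x|\ge5/2$ and*

$$|\hat v-x|\le c\delta,\qquad\mathcal E(\hat v;B_3)\le c\,\mathcal E(v;O)+\delta^M .$$

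*The constant $c$ does not depend on $\Lambda$ or $M$.*

*Proof.* *Step 1: a filling with bounded energy.* Set

$$\lambda_k:=\exp(-k^{q+1}),\qquad\varrho_k:=\lambda_1\cdots\lambda_{k-1}.$$

Choose radial diffeomorphisms $s_k$ equal to $\lambda_kx$ on $B_1$ and to $x$ outside $B_{3/2}$, with $[Ds_k]\le c/\lambda_k$. Extend $g_k:=P_k\circ s_k\circ P_k^{-1}$ by the identity. This is an orientation-preserving bi-Lipschitz homeomorphism supported in $U_k$. Almost everywhere,

$$[Dg_k]\le e^{Ck^{q+1}}\ \text{ in }\mathbb R^n,\qquad[\lambda_k^{-1}Dg_k]\le e^{Ck^q}\ \text{ in }U_{k+1}.$$

Let $\beta_k=g_1\circ\dots\circ g_k$. When $x\in U_k$, each factor $g_j$ with $j<k$ is evaluated at a point of $U_{j+1}$. Consequently

$$[\varrho_k^{-1}D\beta_{k-1}],\ [\varrho_k^{-1}D\beta_k]\le N_k:=\exp(Ck^{q+1})\quad\text{a.e. in }U_k.\tag{3.1}$$

On the other hand, $\varrho_k\le\exp\big(-(k-1)^{q+2}/(q+2)\big)$. Therefore

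$$\Theta_k=\varrho_k^{\,n}N_k^{\,m+n}\le C(\Lambda)\quad\text{for all }k.\tag{3.2}$$

The sets $\beta_k(U_{k+1})$ are compactly nested. They lie in $\beta_{k-1}(P_k(B_{\lambda_k}))$, so by (3.1) they shrink to a point $x_*$. Since $\beta_j=\beta_k$ outside $U_{k+1}$ for $j\ge k$, the limit $\beta$ is a locally bi-Lipschitz homeomorphism

$$\beta:\mathbb R^n\setminus\textstyle\bigcap_kU_k\to\mathbb R^n\setminus\{x_*\}.$$

Repeat the construction with the balls $B_{r_k}$ in place of $U_k$, using smooth radial maps and the same numbers $\lambda_k$. This gives a diffeomorphism $\beta':\mathbb R^n\setminus\overline B_1\to\mathbb R^n\setminus\{0\}$ with the same bounds. Define

$$v_1:=\beta'\circ v\circ\beta^{-1}\ \text{ on }B_3\setminus\{x_*\},\qquad v_1(x_*):=0 .$$

The map $v$ sends $U_k\setminus U_{k+1}$ into $B_{r_k}\setminus B_{r_{k+1}}$. Hence $v_1$ is continuous, and the two factors $\varrho_k$ cancel in $Dv_1$. By (2.1) and (3.1),

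$$\int_{\beta(U_k\setminus U_{k+1})}\varphi(Dv_1)\,dx\le c\,\Theta_k\int_{U_k\setminus U_{k+1}}\varphi(Dv)\,dx .$$

Sum over $k$ and use (3.2). Since a point is removable, $v_1$ has finite energy on $B_3$, with $\int\varphi(Dv_1)\le C(\Lambda)$. Moreover, $v_1=v$ outside $B_{3/2}$ and $v_1(B_{3/2})\subset B_2$.

*Step 2: making the cost small.* Fix a smooth function $\chi_0$ on $(2,\infty)$ with $\chi_0'>0$, equal to $e^{-1/(t-2)}$ near $2$ and to $t$ for $t\ge2.4$. Put $\kappa=\delta^{1/3}$. Let $\chi(x)=\chi_0(|x|)x/|x|$ for $|x|\ge2+\kappa$, continued inside as a multiple of the identity. Set

$$\hat v:=\chi\circ v_1\circ\chi^{-1}.$$

Write $d(x)=\max\{|x|-2,\kappa\}$ and $\mu=e^{-1/d}$. Then $[D\chi/\mu]\le cd^{-2}$ a.e., and $|D^2\chi|\le cd^{-4}\mu$ for $|x|>2+\kappa$.

Both $d$ and $\mu$ vary by bounded factors on the segment from $x$ to $v_1(x)$. Indeed, this segment either lies in $B_2$ or has length at most $\delta\le d^3$.

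For $|x|\ge2+2\kappa$, (2.2) now gives

$$\big(V(D\hat v)+|\hat v-\mathrm{id}|^2\big)\circ\chi\ \det D\chi\le cd^{-c}e^{-n/d}\big(V(Dv)+|v-x|^2\big),$$

and the factor $d^{-c}e^{-n/d}$ is bounded. By (2.1), the set $\chi(B_{2+2\kappa})$ contributes at most $C(\Lambda)\kappa^{-c}e^{-1/\kappa}$ to $\mathcal E(\hat v;B_3)$. This is less than $\delta^M$ for small $\delta$.

Finally, $\chi$ is uniformly Lipschitz and $\chi(B_2)\subset B_\delta$ for small $\delta$. This gives $|\hat v-x|\le c\delta$. ∎

**Proposition 3.3 (Gluing).** *There are constants $R$ and $c$, depending only on $n$ and $\varphi$, with the following property. Let $\Lambda,M\ge1$, $0<h\le1/(4R)$ and $s\in h\mathbb N\cap[\frac12,1]$, and put*

$$S=Q_{s+h}\setminus Q_s,\qquad S^*=Q_{s+Rh}\setminus Q_{s-Rh}.$$

*Let $v$ have finite energy on $Q_2$, with $\int_{Q_2}\varphi(Dv)\le\Lambda$ and $|v-x|\le\delta\le\delta_0(\Lambda,M,h)$. Then there are maps $w_1,w_2$ of finite energy on $Q_2$ such that*

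$$w_1=\begin{cases}x&\text{in }Q_s,\\ v&\text{outside }Q_{s+h},\end{cases}\qquad w_2=\begin{cases}v&\text{in }Q_s,\\ x&\text{outside }Q_{s+h},\end{cases}$$

*$|w_i-x|\le c\delta$, and*

$$\int_SV(Dw_i)\,dx\le c\int_{S^*}\Big(V(Dv)+\frac{|v-x|^2}{h^2}\Big)dx+\delta^M.\tag{3.3}$$

*Proof.* Let $\Gamma_0$ be the component of $\partial S$ on which $w=w_i$ must equal $v$, and let $\Gamma_\infty$ be the other one.

*Step 1: the Whitney cubes.* For $j\ge1$, consider the points of $\overline S$ whose distance from $\Gamma_\infty$ in the maximum norm lies in $[2^{-j}h,2^{1-j}h]$. Tile this layer by closed cubes of the grid $2^{-j}h\mathbb Z^n$.

Write each such cube as $Q=x_Q+\ell_Q[0,1]^n$. Let $y_Q+h[0,1]^n$ be the cube of the grid $h\mathbb Z^n$ that contains it. Colour the cubes with a number of colours depending only on $n$, so that touching cubes have different colours.

*Step 2: an immersion with finitely many models.* We construct a marked immersion $\alpha$ along $\bigcup_Q\partial Q$ that equals the identity near $\Gamma_0$. We require the normalized marked germs

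$$\alpha_Q(z):=h^{-1}\big(\alpha(x_Q+\ell_Qz)-y_Q\big)$$

along $\partial[0,1]^n$ to belong to a finite list depending only on $n$.

Start with the identity and the constant marking along $\Gamma_0$, and proceed one colour at a time. When $Q$ is reached, $\alpha_Q$ is already prescribed along a subpolyhedron of $\partial[0,1]^n$. This datum is determined by:

- the positions of $\Gamma_0$ and of the neighbours $Q'$ relative to $Q$;
- the vectors $(y_{Q'}-y_Q)/h$, and $(x_Q-y_Q)/h$ if $Q$ touches $\Gamma_0$;
- the marked germs $\alpha_{Q'}$ of earlier colours.

By induction there are finitely many such data. For each one, fix once and for all an extension given by §2.3. Cubes of the same colour are disjoint, so these choices do not conflict.

By finiteness, there are $\kappa_0,R>0$ depending only on $n$ with the following properties. The germs define a single smooth map with positive Jacobian on the union of the $2\kappa_0\ell_Q$-neighbourhoods of the sets $\partial Q$. Each $\alpha_Q$ takes values in $Q_{R-1}$.

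*Step 3: lifting and filling.* Let $v_Q(y)=h^{-1}(v(y_Q+hy)-y_Q)$, so that $|v_Q-y|\le\delta/h$. Lift $v_Q$ by $\alpha_Q$ using Lemma 2.2, and rescale to $Q$.

By uniqueness, these lifts agree on overlaps. They define $w$ on the $\kappa_0\ell_Q$-neighbourhoods of the sets $\partial Q$, with $w=v$ near $\Gamma_0$.

Fix an orientation-preserving diffeomorphism $\Xi:\mathbb R^n\to(0,1)^n$ that maps $\mathbb R^n\setminus B_{1/4}$ into the $\kappa_0/2$-neighbourhood of $\partial[0,1]^n$. In each normalized cube, lift $w$ by $\Xi$ to $O$, apply Lemma 3.2 with exponent $M+1$, and conjugate back. This leaves $w$ unchanged near $\partial Q$ and defines it throughout $Q$. By Lemmas 2.2 and 3.2,

$$|w-x|\le c\delta\,\frac{\ell_Q}h,\qquad\int_QV(Dw)\,dx\le c\,\ell_Q^n\big(\mathcal E(v_Q;Q_{R-1})+(\delta/h)^{M+1}\big).$$

The cubes with a given $y_Q$ have total volume at most $h^n$. The sets $y_Q+hQ_{R-1}$, for distinct $y_Q$, lie in $S^*$ and have bounded overlap. Summation gives (3.3) for small $\delta$.

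Finally, $w-x$ tends uniformly to zero at $\Gamma_\infty$ and has gradient in $L^n(S)$. Its extension by zero across $\Gamma_\infty$ therefore belongs to $W^{1,n}$. ∎

### 3.2 A Caccioppoli inequality

Let $u$ be a minimizer. Fix $\Omega'\Subset\Omega$ and a compact set $\mathcal K\subset\mathbb M_+$. Constants may now depend on these sets, on $W$, and on $\sup_{\Omega'}|u|$.

For $Q_r(x_0)\subset\Omega'$, $r\le1$ and $A\in\mathcal K$, define

$$v(x):=\frac4rA^{-1}\Big(u\big(x_0+\tfrac r4x\big)-(u)_{Q_r(x_0)}\Big),\qquad x\in Q_4,\tag{3.4}$$

where $(u)_Q$ denotes the mean over $Q$. Then $v-x$ has mean zero. With $W_0=W(x_0,u(x_0),\cdot)$, put

$$G(F):=W_0(AF)-W_0(A)-DW_0(A):(AF-A).$$

Taylor's formula near $I$, and (W2) away from $I$, give $|G|\le cV$.

Suppose that $\int_{Q_4}V(Dv)\le1$. Let $w$ have finite energy, with $w-v$ compactly supported in $Q_2$ and $|w-v|\le1$. Minimality, (W4) and Lemma 2.1(1) give

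$$\int_{Q_2}G(Dv)\le\int_{Q_2}G(Dw)+cr^\sigma\int_{Q_2}\varphi(Dw).\tag{3.5}$$

We also use the zero-order excess

$$\Psi(x_0,r,A):=\min_{b\in\mathbb R^n}\frac1{r^2|Q_r|}\int_{Q_r(x_0)}|u-b-Ax|^2\,dx .$$

**Lemma 3.4.** *For every $\eta>0$ there are $\varepsilon_\eta,c_\eta>0$ such that $\Phi(x_0,r,A)\le\varepsilon_\eta$ implies*

$$\Phi(x_0,r/8,A)\le\eta\,\Phi(x_0,r,A)+c_\eta\Psi(x_0,r,A)+cr^\sigma .$$

*Proof.* Let $E=\int_{Q_4}V(Dv)$, which we may assume positive, and let $h$ be small. Choose $s\in h\mathbb N\cap[\frac12,1]$ with $\int_{S^*}V(Dv)\le chE$.

If $E$ is small in terms of $h$, Lemma 2.1(1) lets us apply Proposition 3.3 with $\delta=cE^\gamma$ and $M=2/\gamma$. The resulting maps have uniformly bounded energy.

Condition (W3), rescaled to $Q_2$ and applied to $Aw_2$, gives

$$\nu\int_{Q_s}V(Dv)\le\int_{Q_s}G(Dv)+c\int_SV(Dw_2).$$

Inequality (3.5) with $w=w_1$ gives

$$\int_{Q_s}G(Dv)\le c\int_S\big(V(Dv)+V(Dw_1)\big)+cr^\sigma .$$

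Combining these with (3.3), we obtain

$$\int_{Q_{1/2}}V(Dv)\le c(h+E)E+ch^{-2}\int_{Q_4}|v-x|^2+cr^\sigma,$$

with $c$ independent of $h$. Choose $h$ and then $\varepsilon_\eta$ small, and scale back. ∎

### 3.3 Approximate $\mathcal A$-harmonicity and excess decay

Define the hybrid excess $\Phi_*(x_0,r,A):=\Phi(x_0,r,A)+r^{\sigma/2}$.

**Lemma 3.5.** *There are $\varepsilon_*,c_*>0$ and $\tau\in(0,1)$ with the following property. If $Q_r(x_0)\subset\Omega'$, $A\in\mathcal K$ and $\Phi_*(x_0,r,A)\le\varepsilon_*$, then some $A'\in\mathbb M_+$ satisfies*

$$|A'-A|\le c_*\Phi_*(x_0,r,A)^{1/2},\qquad\Phi_*(x_0,\tau r,A')\le\tfrac12\Phi_*(x_0,r,A).$$

*Proof.* The constants $c_*$ and $\tau$ are fixed below. Suppose the conclusion fails along a sequence $(x_j,r_j,A_j)$ with $\varepsilon_j^2:=\Phi_*(x_j,r_j,A_j)\to0$. Note that $r_j^\sigma\le\varepsilon_j^4$.

Define $v_j$ and $G_j$ as in §3.2, and write $v_j=x+\varepsilon_j\xi_j$. Along a subsequence, $\xi_j\rightharpoonup\xi$ in $W^{1,2}(Q_4)$ with $\|\xi\|_{W^{1,2}}\le c$, and $\mathcal A_j:=D^2G_j(I)\to\mathcal A$. By Lemma 2.1(1), $v_j\to x$ uniformly on $Q_2$. Applying (W3) to small smooth perturbations shows that $\mathcal A$ satisfies the Legendre–Hadamard condition with a uniform constant.

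*Step 1: the limit is $\mathcal A$-harmonic.* Let $T_j(F)=DG_j(F)F^T$. By (W1) and (W2), for each $\eta>0$,

$$|T_j(F)-\mathcal A_j(F-I)|\le\eta|F-I|+c_\eta V(F).\tag{3.6}$$

Given $\psi\in C_c^\infty(Q_2;\mathbb R^n)$, the map $w=v_j+\varepsilon_j\psi(v_j)$ is admissible in (3.5) for large $j$. For $t\in[0,1]$ put

$$H_j=D\psi(v_j),\qquad F_{j,t}=(I+t\varepsilon_jH_j)Dv_j .$$

By (2.2), $\int_{Q_2}V(F_{j,t})\le c(\psi)\varepsilon_j^2$. Also $(F_{j,t}-I)/\varepsilon_j\rightharpoonup D\xi+tD\psi$ in $L^2(Q_2)$. Dividing (3.5) by $\varepsilon_j^2$ gives

$$-c\varepsilon_j^2\le\int_0^1\!\!\int_{Q_2}\varepsilon_j^{-1}T_j(F_{j,t}):H_j(I+t\varepsilon_jH_j)^{-1}\,dx\,dt .$$

By (3.6), the limit of this inequality is

$$0\le\int_{Q_2}\mathcal A\big(D\xi+\tfrac12D\psi\big):D\psi\,dx.$$

Replace $\psi$ by $\pm\theta\psi$ and let $\theta\to0$. It follows that $\operatorname{div}(\mathcal AD\xi)=0$ in $Q_2$. Interior estimates then give $|D\xi(0)|\le c$ and

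$$\frac1{|Q_\rho|}\int_{Q_\rho}|\xi-\xi(0)-D\xi(0)x|^2\,dx\le c\rho^4\qquad(0<\rho\le4).\tag{3.7}$$

*Step 2: decay.* Set $A_j'=A_j(I+\varepsilon_jD\xi(0))$. Then $|A_j'-A_j|\le c_*\varepsilon_j$, which fixes $c_*$. Define

$$e_i:=\limsup_{j\to\infty}\varepsilon_j^{-2}\Phi(x_j,8^{-i}r_j,A_j').$$

By (2.2), $e_0\le c$, so every $e_i$ is finite. Thus Lemma 3.4, for a compact neighbourhood of $\mathcal K$ and with $\eta=1/128$, applies at each fixed scale $8^{-i}r_j$ once $j$ is large.

The strong $L^2$ convergence of $\xi_j$ and (3.7) yield

$$e_{i+1}\le\tfrac1{128}e_i+c\,64^{-i}.$$

Hence $e_i\le c_1 64^{-i}$, with $c_1$ independent of the sequence. Fix $\tau=8^{-i}$ such that $c_1\tau^2+\tau^{\sigma/2}<\frac12$. The conclusion then holds for large $j$, a contradiction. ∎

### 3.4 Proof of Theorem 1.1

Let $x_0$ be a Lebesgue point of $Du$ and of $\varphi(Du)$, with $A=Du(x_0)\in\mathbb M_+$. By (2.1),

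$$V(A^{-1}Du)\le c(A)\big(|Du-A|+|\varphi(Du)-\varphi(A)|\big).$$

Thus $x_0\in\Omega_0$, and $\Omega_0$ has full measure.

Now let $x_0\in\Omega_0$ be arbitrary, with associated matrix $A$. Take for $\mathcal K$ a closed ball about $A$ in $\mathbb M_+$, and for $\Omega'$ a neighbourhood of $x_0$. Choose $\varepsilon\le\varepsilon_*$ such that $4c_*\varepsilon^{1/2}$ is less than the radius of $\mathcal K$.

There is a small $r$ with $\Phi_*(x_0,r,A)<\varepsilon$. By continuity, the same inequality holds with $x_0$ replaced by any $x$ in a neighbourhood $U$ of $x_0$.

For $x\in U$, repeated use of Lemma 3.5 gives matrices $A_k(x)$, starting from $A_0=A$, such that

$$\Phi_*(x,\tau^kr,A_k)\le2^{-k}\varepsilon,\qquad|A_{k+1}-A_k|\le c_*2^{-k/2}\varepsilon^{1/2}.$$

The choice of $\varepsilon$ keeps every $A_k$ in $\mathcal K$. Since $|Du-A_k|^2\le cV(A_k^{-1}Du)$, Campanato's criterion shows that $Du$ is locally Hölder continuous in $U$. Moreover $Du(x)=\lim_kA_k(x)\in\mathcal K$. Hence $\det Du>0$ in $U$ and $U\subset\Omega_0$.

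In $\Omega_0$, all sufficiently small smooth variations with compact support preserve the sign of the Jacobian. If $W$ is smooth, $u$ therefore solves the Euler–Lagrange system there. By (W3) this system satisfies the strict Legendre–Hadamard condition, and difference quotients together with Schauder estimates give smoothness. ∎

### 3.5 Proof of Theorem 1.2

Necessity follows by extending $\zeta$ periodically and rescaling, as in [6].

For sufficiency we use the blow-up method [18]. Let $u_j\rightharpoonup u$ with $\mathcal F(u_j)$ converging to a finite limit. We may assume that $W(Du_j)\,dx\overset*\rightharpoonup\mu$. It suffices to prove, for a.e. $x_0$, that

$$W(A)\le\omega,\qquad\text{where }A=Du(x_0),\quad\omega=\frac{d\mu}{dx}(x_0).$$

For a.e. $x_0$, rescaling and a diagonal argument give maps $v_j$ on $Q_4$ with $v_j\to Ax$ in $L^n$ and $W(Dv_j)\,dx\overset*\rightharpoonup\omega\,dx$. By Lemma 2.1(1), the convergence of $v_j$ is locally uniform.

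The positive functions $\det Dv_j$ converge to $\det A$ in the sense of distributions, so $\det A\ge0$. If $\det A=0$, they would tend to zero in $L^1(Q_2)$. By (φ1) and Fatou's lemma, this contradicts the energy bound. Hence $A\in\mathbb M_+$.

Apply Proposition 3.3 to $A^{-1}v_j$, with $s=1$ and $1/h$ a large integer. Use (1.3), rescaled to $Q_2$, for the map $Aw_2$. Together with (2.1) and (3.3), this gives

$$|Q_{1+h}|\,W(A)\le\int_{Q_1}W(Dv_j)\,dx+c\int_{S^*}\big(1+W(Dv_j)\big)\,dx+o(1)$$

as $j\to\infty$, where $c$ is independent of $h$. In the limit,

$$|Q_{1+h}|\,W(A)\le|Q_1|\,\omega+c(1+\omega)h .$$

Letting $h\to0$ proves $W(A)\le\omega$. The existence statement follows from (φ3) by the direct method. ∎
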